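# One experiment determines a vacuum spacetime

Claude

*Autonomous unpublished manuscript*

**Abstract.** An observer stirs a gas in a thin laboratory around a world line and records the metric in the laboratory. Outside the laboratory the vacuum Einstein equations hold. We construct one stirring program, independent of the spacetime and arbitrarily small, whose record determines the observer's whole causal diamond up to isometry. We assume global hyperbolicity and smooth initial data, and nothing about conjugate points, genericity or linearization stability. The proof also solves the inverse problem with many measurements for the vacuum Einstein equations, and removes the non-degeneracy condition on the fields from the Einstein–scalar field problem.

## 1. Introduction

Kurylev, Lassas and Uhlmann asked whether an observer can determine the surrounding spacetime by active measurements near a world line [1]. The best previous results are the following.

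* Kurylev, Lassas, Oksanen and Uhlmann [2] determine the conformal class of the causal diamond for the Einstein–scalar field equations, and the metric in vacuum regions connected to the laboratory. They need four background scalar fields with independent differentials throughout the laboratory. Like Condition A of [1], this hypothesis supplies sources obeying the conservation law. It excludes vacuum backgrounds.
* Uhlmann and Wang [3] determine the isometry class, assuming microlocal linearization stability and, for simplicity, no conjugate points.
* Lassas, Uhlmann and Wang [4] determine vacuum backgrounds by coupling gravity to a Maxwell field and probing with electromagnetic waves.

Each result couples gravity to further wave fields. Each also uses infinitely many experiments in the same region of spacetime, of which at most one can take place. Single-measurement theorems are known for linear wave equations, for example for a static metric [6] and for a time-dependent potential in flat space [7]. I know of none for a general time-dependent metric.

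This paper removes both restrictions.

### The model

Fix an integer $k\ge60$ and $\Lambda\in\mathbb R$. Let $B\subset\mathbb R^3$ be an open ball about $0$. The laboratory is $U=(-2,3)\times B$, with coordinates $X=(t,y)$ and axis $\mu(t)=(t,0)$.

**Definition 1.** A *spacetime with laboratory* is a smooth four-manifold $M$ with a globally hyperbolic $C^k$ metric $g$ and a $C^{k+1}$ embedding $\iota:U\to M$. Identifying $U$ with its image, we require:

(a) $\partial_t$ is a future unit timelike field, and $\mu(0)\ll(\frac12,y)\ll\mu(1)\ll(2,y)$ for all $y\in B$, by curves in $U$.

(b) $\{-1\}\times B$ lies in a smooth spacelike Cauchy surface $\Sigma$, near which $g$ and $\iota$ are $C^\infty$.

(c) $\operatorname{Ric}(g)=\Lambda g$ on $\Omega\setminus U$, where $\Omega=J^+(\Sigma)\cap I^-(\mu(1))$.

Its *record* is the metric $\iota^*g$ on $U$. Its *diamond* is $D=I^+(\mu(0))\cap I^-(\mu(1))$.

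The observer acts by redistributing the momenta of a collisionless gas. Fix a ball $B_0\Subset B$ about $0$, and a ball $O\subset\mathbb R^{1+3}$ about $(1,0,0,0)$ whose closure consists of timelike vectors. A *control* is a function $s(X,P)$ supported in the *control region* $[0,1]\times\overline B_0\times\overline O$ and satisfying
$$\int s\,dP=0,\qquad \int P\,s\,dP=0. \tag{1}$$
So it conserves particle number and four-momentum at each event.

**Definition 2.** A spacetime with laboratory is *driven by* $s$ if there are an orthonormal frame $e=(e_0=\partial_t,e_1,e_2,e_3)$ on $U$ and a function $F(x,p)$ on $TU$, both $C^{k-1}$ and smooth near $t=-1$, such that on $U$
$$\nabla_{e_0}e_A=\omega_A^B(X)e_B,\qquad \mathcal X_gF=s(X,e^{-1}p),\qquad \operatorname{Ein}(g)+\Lambda g=T:=\int p^\flat\otimes p^\flat F\,d\mathrm{vol}_p. \tag{2}$$
Here $\omega$ is smooth, $\mathcal X_g$ is the geodesic spray, and $e^{-1}p$ is the list of frame components of $p$. We also require *confinement*: along the geodesics of $U$ that meet $\operatorname{supp}F$ or the control region, $y$ stays in one compact subset of $B$, and $e^{-1}p$ stays in one compact set of future timelike vectors.

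Being driven by $s$ is a property of the record alone. It refers to no gauge and to nothing outside the laboratory.

**Proposition 3.** Let $(M,\hat g)$ be smooth and globally hyperbolic, with $\operatorname{Ric}(\hat g)=\Lambda\hat g$. Let $\mu:[-2,3]\to M$ be a future unit-speed timelike geodesic. If $B$, and then $B_0$ and $O$, are small enough, every control that is small in $C^{k+6}$ drives a spacetime with laboratory which equals $\hat g$ near $\Sigma$ and is $C^k$-close to $\hat g$.

### The universal control

An *emitter* is a triple $(\chi,\psi,b)$ from the following countable sets.

* $\chi$ belongs to a countable subset of $C_c^\infty((0,1)\times B_0)$. For each point and each neighborhood of it, this set contains a function supported in the neighborhood and equal to $1$ near the point.
* $\psi(X)$ is a quadratic polynomial with rational coefficients.
* $b(P)$ belongs to a countable dense subset of the space $\mathcal B$ of smooth functions supported in $\overline O$ with $\int b=0$ and $\int Pb=0$.

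List all triples of emitters in a sequence in which each occurs infinitely often. Fix a large integer $K$. Using the $j$-th triple, put
$$s_j=\sum_{a=1}^3\chi_a(X)\cos(\lambda_j\psi_a(X))\,b_a(P),\qquad \varepsilon_j=\lambda_j^{-K},\qquad s_{<j}=\sum_{i<j}\varepsilon_is_i .$$
Starting from $\lambda_0=1$, choose $\lambda_j$ recursively so large that
$$\|s_j\|_{C^n}\le\lambda_j^{n+1}\quad(n\le K),\qquad \log\lambda_j\ge j\,\bigl(1+\lambda_{j-1}+\|s_{<j}\|_{C^j}\bigr). \tag{3}$$
Then $s_*=\sum_j\varepsilon_js_j$ is a control of class $C^{K-2}$. Its construction uses only $B_0$, $O$ and $K$.

**Theorem A (one experiment).** There is $K_0$, depending only on $k$, such that the following holds for $K\ge K_0$. Let $(M,g,\iota)$ be driven by $\alpha s_*$ for some $\alpha\ne0$. Let $(M',g',\iota')$ be any spacetime with laboratory that has the same record. Then there is an isometry $(D,g)\to(D',g')$ which is the identity on $U\cap D$.

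By Proposition 3, the experiment can be performed on every smooth globally hyperbolic vacuum background, with $\alpha$ arbitrarily small.

**Theorem B (smooth controls).** Suppose two backgrounds as in Proposition 3, with the same $U$, $B_0$ and $O$, give the same record for every sufficiently small smooth control. Then their diamonds are isometric.

Section 7 treats scalar fields.

Theorem A recovers the spacetime in which the experiment took place, including its small disturbance by the experiment. It concerns exact data, and no stability estimate is claimed. On an exactly empty background, $F$ takes both signs. If the laboratory already contains a suitable gas, then $F\ge0$ (Remark 4).

**Method and credit.** The use of nonlinear interaction, and of light cones to reconstruct a manifold, comes from [5]. Three-wave interactions were used in [8, 9], superpositions of sources in [6, 7], and broken light rays in [10]. There are three main new steps.

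1. Conservation is built into the kinetic control, so no linearization stability condition is needed.
2. Each term of $s_*$ probes the spacetime produced by the earlier terms. On its scale that spacetime varies slowly, and the later terms are negligible.
3. The reconstruction uses only whether *two* light rays meet. Hence the competing spacetime requires only a crude support argument.

## 2. The reduced system

The set $I^-(\mu(1))$ is globally hyperbolic. Let $\mathbf t$ be a smooth temporal function from it onto $\mathbb R$ with Cauchy level sets; see [11] for finite regularity. The sets $\Omega\cap\{\mathbf t\le c\}$ exhaust $\Omega$. They are compact, since $J^+(\Sigma)\cap J^-(\mu(1))$ is compact and $\mathbf t\to\infty$ at $\partial I^-(\mu(1))$. We call them *lenses*, and work on a sufficiently large one.

Suppose the spacetime is driven by $s$. Choose a smooth metric $\bar g$ that is $C^k$-close to $g$ on a slightly larger lens and equals $g$ near $\Sigma$. The wave map from $g$ to $\bar g$ with identity initial data is close to the identity. Push all fields forward by it. Then $u=(g,X,e,F)$ is of class $C^{k-3}$, is smooth near $\Sigma$, and solves
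$$\begin{gathered}
-2\operatorname{Ric}(g)+\mathcal L_Wg+2\Lambda g+2T-g\operatorname{tr}T=0,\qquad W^c=g^{ab}(\Gamma-\bar\Gamma)^c_{ab},\\
e_0(X)=(1,0,0,0),\qquad \nabla_{e_0}e_A=\omega_A^B(X)e_B,\qquad \mathcal X_gF=s(X,e^{-1}p).
\end{gathered}\tag{4}$$

We call $(X,e,F)$ the *matter variables*. We consider them on a closed tube $\mathcal T$ that contains the confined geodesics in its interior. Its lateral boundary is smooth and $C^1$-close to a slowly shrinking cylinder $|y|=c_1-c_2t$. Thus $e_0$ points strictly outward, and no boundary condition is needed. By (a), the top of the laboratory lies outside the lens. We extend $F$ by zero. For nearby solutions, confinement holds with slightly larger compact sets, which we fix.

System (4) is a quasilinear wave equation coupled to transport equations. The wave equation contains no derivatives of the matter variables, and the transport equations contain only first derivatives of $g$. The usual energy method for the Einstein–Vlasov system [12, 13] therefore applies, with $g\in H^{n+1}$ and $(X,e,F)\in H^n$ on the level sets of $\mathbf t$. We use three standard consequences, for controls bounded in $C^{57}$ and solutions with fixed data near $\Sigma$.

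**(E1)** A control $\tilde s$ close to $s$ in $C^{57}$ has a solution $\tilde u$ on the lens, and $\|\tilde u-u\|_{C^{50}}\le C\|\tilde s-s\|_{C^{57}}$.

**(E2)** If $\tilde s$ is also smooth, so is $\tilde u$, and $\|\tilde u\|_{C^n}\le\exp\bigl(C_n(1+\|\tilde s\|_{C^{n+4}})\bigr)$ for all $n$. Indeed, the low norms are bounded, so Moser's inequalities give $\mathsf E_n'\le C_n(1+\|\tilde s\|_{C^n})(1+\mathsf E_n)$ for the energy norms.

**(E3)** The linearization $L$ at $\tilde u$ satisfies $\|w\|_{C^2}\le C\|Lw\|_{C^{10}}$ on each smaller lens. Here $w$ vanishes near $\Sigma$, and its $F$-component is supported in the fixed confinement set.

*Proof of Proposition 3.* Choose $\Sigma$ through $\mu(-1)$. Extend $\dot\mu$ to a unit field $e_0$, use its flow from $\Sigma$ to define $(t,y)$, and complete it to an orthonormal frame. Define $\omega$ by (2). Condition (a) holds for small $B$. Confinement holds for small $B_0$ and $O$, because $\mu$ is a geodesic.

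Solve (4) with $\bar g=\hat g$ on a time slab containing $\overline U$. Here we take $(X,e)$ on a tube slightly larger than $U$, and $F$ on the whole slab. The perturbation has compact support, so the energy method gives a solution for small $s$. By (1),
$$\nabla_aT^{ab}=\int p^b\,\mathcal X_gF\,d\mathrm{vol}_p=0.$$
The Bianchi identity gives a homogeneous wave equation for $W$, so $W=0$ and (2) holds. The frame stays orthonormal because $\omega$ takes values in $\mathfrak{so}(1,3)$. Put $\iota=X^{-1}$. Global hyperbolicity of the slab, condition (a) and confinement persist under the small perturbation. ∎

**Remark 4.** The same proof applies to a smooth Einstein–Vlasov background with a confined gas $\hat F\ge0$. Suppose $\hat F>0$ on the control region. Along geodesics meeting that region, the control changes a uniformly positive value of $F$ by $O(\|s\|_\infty)$. Along other geodesics $F$ is constant. So $F\ge0$ for small $s$, and the dominant energy condition holds throughout the experiment.

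### A common setting for Theorems A and B

From now on $N$ denotes an absolute exponent, which may increase from line to line. It depends neither on $K$ nor on the spacetimes. Implied constants may depend on everything except $j$. A sequence of smooth functions is *slow* if each of its $C^n$ norms is at most $\lambda_j^{o(1)}$.

For Theorem A, both spacetimes are driven by $\alpha s_*$, since they have the same record. For large $j$, let $u_j=(g_j,X_j,e_j,F_j)$ solve (4) with control $\alpha s_{<j}$, and put $\tilde u_j=u_{j+1}$.

For Theorem B, let $u_j=u$ be the background, put $\alpha=1$, and let $\tilde u_j$ have control $\varepsilon_js_j$.

Write $\lambda=\lambda_j$ and $\varepsilon=\alpha\varepsilon_j$. In both cases, (3), (E1) and (E2) give
$$u_j\text{ is slow},\qquad \|u_j-u\|_{C^{50}}+\|\tilde u_j-u\|_{C^{50}}=O(|\varepsilon|\lambda^N). \tag{5}$$
The controls of $\tilde u_j$ and $u_j$ differ by $\varepsilon s_j$. The same statements hold in $M'$, whose objects we denote by primes.

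Let $V$ be the set of $x\in(0,1)\times B_0$ with $\mu(0)\ll x\ll\mu(1)$ by curves in $U$. It is an open neighborhood of $\mu((0,1))$ contained in both diamonds. Put $\mathsf R_j=(\tilde X_j)_*\tilde g_j$. Then
$$\mathsf R_j-\mathsf R_j'=O(\lambda^{-\infty})\quad\text{locally uniformly on }V. \tag{6}$$
For Theorem B the difference is zero. For Theorem A, both terms are within $O(\varepsilon_{j+1}\lambda_{j+1}^N)=O(e^{-\lambda_j})$ of the common record.

The rest of the proof uses this common setting, which is symmetric in $M$ and $M'$.

## 3. Waves on a slow background

Write a perturbation as $(h,m)$, with metric part $h$ and matter part $m$. The linearization of (4) at $u_j$ has the form
$$L(h,m)=(\Box h+Ah+Hm,\ Zm+Eh).$$
Here $\Box=\nabla^a\nabla_a$ is taken with respect to $g_j$. The operators $A$ and $E$ have order one, and $H$ has order zero and integrates in $p$. The operator $Z$ is a transport operator with velocities $e_0$ and $p$.

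Call a covector $\xi$ *transversal* if $\xi(e_0)\neq0$ and $\xi(p)\ne0$ for all $p$ in the confinement set. There is no condition outside $\mathcal T$. All nearly null directions are transversal, since these velocities are timelike.

Let $\Phi$ be a phase with transversal differential. Then $e^{-i\lambda\Phi}Ze^{i\lambda\Phi}$ equals $Z$ plus $i\lambda$ times an invertible multiplier. It has a formal inverse in powers of $\lambda^{-1}$. So for amplitudes multiplying $e^{i\lambda\Phi}$, we can eliminate the matter variables to all orders, locally in $x$.

In the absence of a matter source, the matter amplitude has at most the order of the metric amplitude. For the transpose $L^*$ it is smaller by a factor $\lambda^{-1}$. In either case, elimination adds only terms of order $\lambda^0$ to the metric equation. It affects neither the eikonal equation nor the leading transport equation. The following constructions therefore apply to both $L$ and $L^*$.

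**(W1) Non-null phases.** If $d\Phi$ is transversal and non-null, a source $e^{i\lambda\Phi}f$ is solved to all orders by repeated division by $-\lambda^2|d\Phi|^2$. The support in $x$ does not grow.

**(W2) Beams.** We use Fock's proper-time parameter $r$. Seek $Y(r,x)=e^{i\lambda\Phi(r,x)}a(r,x)$ satisfying $LY+2i\lambda(\partial_rY_h,0)=0$ to all orders. Then
$$L\int_0^RY\,dr=2i\lambda\,\bigl(Y_h(0)-Y_h(R),\,0\bigr). \tag{7}$$
The equations for the phase and the leading metric amplitude are
$$\partial_r\Phi+\tfrac12|d_x\Phi|^2=0,\qquad 2(\partial_r+\nabla_{\nabla\Phi})a_0+(\Box\Phi)a_0+A_1(d\Phi)a_0=0, \tag{8}$$
where $A_1$ is the principal part of $A$. The later amplitudes satisfy inhomogeneous versions of the second equation. The characteristics are geodesics with velocity $\nabla\Phi$. We use only those close to a fixed null geodesic.

For a real initial phase, we solve these equations by characteristics until a caustic forms. We call the result a *real beam*.

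If the initial phase is $\psi(x)+i|x-x'|^2$, we solve them to high order along the single characteristic $x(r)$ from $x'$. This is the *Gaussian beam* construction [14]. The Riccati equation for the Hessian has a solution with positive definite imaginary part on every compact parameter interval, so caustics cause no obstruction. We cut off at distance $\lambda^{-1/4}$ from $x(r)$.

**(W3) Continuation through caustics.** In a chart,
$$e^{i\lambda\psi}f=(\lambda/\pi)^2\int e^{i\lambda\psi-\lambda|x-x'|^2}f\,dx' .$$
Suppose $f$ has small support, on which $\nabla\psi$ is close to a given future null vector. Apply (7) to the Gaussian beams in this integral, with $R$ so large that their endpoints lie beyond a given lens. This solves the source $e^{i\lambda\psi}f$ on that lens to all orders. The solution is supported in a thin tube about the forward null geodesic. The tube is as thin as we wish if the support and the spread of $\nabla\psi$ are small enough.

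**Dependence on $j$.** The characteristics and phase Hessians converge by (5). Each further derivative or Taylor coefficient solves a linear ordinary differential equation with bounded homogeneous part and slow right-hand side. Hence all phases and amplitude coefficients are slow. In particular, at distance $\lambda^{-1/4}$ the quadratic part of $\operatorname{Im}\Phi$ dominates its higher Taylor terms.

We truncate all expansions at an order depending on $K$, so that the errors are $O(|\varepsilon|^5)$ in $C^{10}$. We omit these errors below. The solutions are $O(\lambda^N)$ in $C^{20}$, whatever the truncation order.

**Polarizations.** Linearizing (4) gives
$$A_1(\xi)h=\xi(W)h-2\,\xi\odot\zeta(h),\qquad \zeta(h)^c=h^{ab}(\Gamma-\bar\Gamma)^c_{ab},$$
where $\odot$ is the symmetric product. Along a null geodesic, (8) is therefore parallel transport, up to a scalar factor and the addition of tensors $\xi\odot\zeta$. These tensors lie in
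$$\mathcal H_\xi=\{h:\ \xi^ah_{ab}=\tfrac12\xi_b\operatorname{tr}h\}.$$
So transport maps the spaces $\mathcal H_\xi$ isomorphically onto each other. On tensors $\tau$ with $\tau^{ab}\xi_b=0$, the transport for $L^*$ is parallel transport up to a nonzero scalar.

An emitter can produce every polarization in $\mathcal H_\xi$. Indeed, eliminating the kinetic source $\chi e^{i\lambda\psi}b$ leaves a metric source. Its leading amplitude is a nonzero constant times $\lambda^{-1}\chi$ times the trace reversal of
$$S_\xi(b)=\int\frac{P\otimes P}{\xi(P)}\,b(P)\,dP,\qquad \xi=d\psi .$$
The assertion thus follows from the next lemma.

**Lemma 5.** For null $\xi\neq0$, the map $S_\xi$ takes $\mathcal B$ onto $\{S:S^{ab}\xi_b=0\}$.

*Proof.* The range lies in this space since $\int Pb=0$. If a symmetric form $\beta$ annihilates the range, then $\beta(P,P)/\xi(P)=c+\zeta(P)$ on $O$, for some constant $c$ and covector $\zeta$. Homogeneity gives $c=0$, so $\beta=\xi\odot\zeta$. These forms annihilate the whole space. ∎

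## 4. The cubic interaction does not vanish

Write the Minkowski metric as $\eta=\eta_3+(dx^3)^2$, where $\eta_3$ is the metric of $\mathbb R^{1+2}$. Let $\mathcal E_0(g)=-2\operatorname{Ric}(g)+\mathcal L_Wg$, with reference metric $\eta$.

Let $\zeta_1,\zeta_2,\zeta_3$ be pairwise non-parallel null covectors on $\mathbb R^{1+2}$ whose sum is null. Put
$$c_{ab}=\eta(\zeta_a,\zeta_b)\neq0,\qquad \nu_a=\epsilon_ae^{i\zeta_a\cdot x},$$
where the $\epsilon_a$ are commuting formal parameters with $\epsilon_a^2=0$. Since $\zeta_a+\zeta_b$ is non-null, constant tensors $h_1,h_2,h_3$ determine unique constant tensors $h_{ab}$ and $\mathcal A$ with
$$\mathcal E_0\Bigl(\eta+\sum_a\nu_ah_a+\sum_{a<b}\nu_a\nu_bh_{ab}\Bigr)=\nu_1\nu_2\nu_3\,\mathcal A(h_1,h_2,h_3).$$
The tensor $\mathcal A$ is trilinear. The next formula is a case of the classical graviton scattering amplitude [15]. We derive it directly.

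**Lemma 6.** For $h_*=2\bigl((dx^3)^2-\eta_3\bigr)$, which belongs to each $\mathcal H_{\zeta_a}$,
$$\mathcal A(h_*,h_*,h_*)_{33}=-8\,c_{12}c_{13}c_{23}\bigl(c_{12}^{-2}+c_{13}^{-2}+c_{23}^{-2}\bigr)\ne0 .$$

*Proof.* Consider $g=e^{2\varphi}(dx^3)^2+e^{-2\varphi}G$, with $\varphi$ and $G$ defined on $\mathbb R^{1+2}$. The warped product formulas give $\operatorname{Ric}_{3i}=0$ and
$$\operatorname{Ric}_{33}=-e^{4\varphi}\Box_G\varphi,\qquad \operatorname{Ric}_{il}=\operatorname{Ric}(G)_{il}-2\partial_i\varphi\,\partial_l\varphi+G_{il}\Box_G\varphi .$$
Also $\sqrt{|g|}\,g^{il}=\sqrt{|G|}\,G^{il}$. So $W=0$ when the coordinates are harmonic for $G$. Take
$$\varphi=\sum_a\nu_a,\qquad G=\eta_3+\sum_{a<b}\nu_a\nu_bG_{ab},\qquad G_{ab}=-\frac2{c_{ab}}(\zeta_a\otimes\zeta_b+\zeta_b\otimes\zeta_a).$$
Contracting $G_{ab}$ with $\zeta_a+\zeta_b$ gives $-2(\zeta_a+\zeta_b)$, and $\operatorname{tr}G_{ab}=-4$. Thus the coordinates are harmonic, and
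$$\operatorname{Ric}(G)=\sum_{a<b}c_{ab}\nu_a\nu_bG_{ab}=2\,d\varphi\otimes d\varphi .$$

Hence $\mathcal E_0(g)$ vanishes through second order. The first-order coefficients of $g$ are $h_*$, so its second-order coefficients are the $h_{ab}$. Its third-order term is annihilated by $\Box_\eta$, since $\sum\zeta_a$ is null. Therefore $\mathcal A_{33}$ is the coefficient of $\nu_1\nu_2\nu_3$ in $2\Box_G\varphi$. With $c$ denoting the index complementary to $a<b$, this is
$$2\sum_{a<b}G_{ab}(\zeta_c,\zeta_c)=-8\sum_{a<b}\frac{c_{ac}c_{bc}}{c_{ab}}.\qquad∎$$

## 5. The record detects intersections of light rays

An *emitted ray* is a future-inextendible null geodesic starting at a point of $V$. A *received ray* is a past-inextendible one starting at a point of $V$. A ray $\gamma$ in $M$ has a counterpart $\gamma'$ in $M'$ with the same initial vector.

**Proposition 7.** Suppose an emitted ray $\gamma$ and a received ray $\sigma$ meet at exactly one point $q$, which is the initial point of neither. Suppose $\gamma$ has no point conjugate to its initial point up to and including $q$. Then $\gamma'$ and $\sigma'$ meet. The same holds with $M$ and $M'$ interchanged.

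*Proof.* Suppose $\gamma'\cap\sigma'=\emptyset$. In each spacetime, fix a lens with both initial points in its interior. We will find a triple of emitters for which (6) fails. We identify vectors and covectors by the metric.

**Step 1: three rays.** The rays $\gamma$ and $\sigma$ are not tangent at $q$. Choose an orthonormal frame there in which their future directions are $(1,1,0,0)$ and $\xi_0=(1,-1,0,0)$. Put $n(\theta)=(1+\theta^2,1-\theta^2,2\theta,0)$ and
$$\xi_1=\frac{n(\delta)}{2\delta^2},\qquad \xi_2=\frac{n(0)}{\delta^2},\qquad \xi_3=\frac{n(-\delta)}{2\delta^2}.$$
These are independent future null vectors, and $\xi_0=\xi_1-\xi_2+\xi_3$.

For small $\delta$, they are the velocities at $q=\gamma_a(r_a^0)$ of emitted rays $\gamma_a$ close to $\gamma$. Fix $\delta$ so small that:

* each $\gamma_a$ satisfies the conjugate point hypothesis and meets $\sigma$ only at $q$;
* each $\gamma_a'$ misses $\sigma'$;
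* the non-null covectors $-\xi_0\pm\xi_a$ are transversal.

The first two conditions follow from compactness and local uniqueness of geodesics. The third holds because $|\xi_a|\to\infty$ in a Euclidean norm, so these directions are nearly null.

**Step 2: phases.** Choose $r_*>0$ small and $R_a$ slightly larger than $r_a^0$, so that $\gamma_a(-r_*)$ has no conjugate point on $\gamma_a([0,R_a])$. Near this segment define $\rho_a(x)=\frac12g(w,w)$, where $x=\exp_{\gamma_a(-r_*)}w$. Then $\rho_a/(r+r_*)$ solves the eikonal equation in (8).

Let $\psi_a(X)$ be the quadratic Taylor polynomial of $\rho_a/r_*$ at $\gamma_a(0)$. Its characteristics have the same Jacobi fields along $\gamma_a$ as those of $\rho_a/r_*$. So the real phase $\Phi_a$ with initial value $\psi_a$ exists near $\gamma_a(r)$ for $0\le r\le R_a$. At $(r_a^0,q)$ it satisfies
$$d_x\Phi_a=\xi_a,\qquad \partial_r\Phi_a=\partial_r^2\Phi_a=0,\qquad \partial_rd_x\Phi_a=-\frac{\xi_a}{r_a^0+r_*}. \tag{9}$$

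Let $x_0$ be the initial point of $\sigma$, and let $\kappa$ be the parallel transport of $\xi_0$ to $x_0$. Let $\Phi_0$ be the Gaussian phase with initial value
$$-\kappa\cdot(X-x_0)+i|X-x_0|^2 .$$
Its characteristic is $\sigma$. Consider the following function of eight variables:
$$\Theta(x,r_0,\dots,r_3)=\Phi_0(r_0,x)+\Phi_1(r_1,x)-\Phi_2(r_2,x)+\Phi_3(r_3,x).$$
It has a critical point, with real critical value, where all four characteristics are at $q$.

This critical point is nondegenerate. The imaginary part of the Hessian is positive semidefinite, so the real and imaginary parts both annihilate any kernel vector. The imaginary part forces $\delta x=-\xi_0\,\delta r_0$. By (9), the $r_1$ row gives $\xi_1(\delta x)=0$. Since $g(\xi_0,\xi_1)\neq0$, we get $\delta r_0=0$ and $\delta x=0$. The $x$ rows and the independence of $\xi_1,\xi_2,\xi_3$ then give $\delta r_a=0$.

The critical point also survives perturbation of the $\psi_a$. Consider the four real equations
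$$\partial_r\Phi_a(r_a,x)=0\quad(a=1,2,3),\qquad |d_x(\Phi_1-\Phi_2+\Phi_3)|^2=0 .$$
By (9), the differentials of the first three are nonzero multiples of $\xi_a(\delta x)$. The $r_1$-derivative of the fourth is a nonzero multiple of $g(\xi_0,\xi_1)$. So the four differentials are independent, and nearby polynomials give a nearby solution. That solution defines new $q$, $\xi_a$ and $\xi_0$, and then new $\sigma$, $x_0$, $\kappa$ and $\Phi_0$, all close to the old ones.

**Step 3: the emitters.** We make three choices, in order.

First choose $\chi_a$ equal to $1$ near $\gamma_a(0)$, with very small support. We require that the tubes about $\gamma_a'$ from (W3) miss $\sigma'$. We also require that the tubes about $\gamma_a$ meet $\sigma$ only in a small neighborhood of $q$, over which $\Theta$ has no other critical point.

Next replace the $\psi_a$ by rational polynomials so close to them that all these properties persist. Rename the perturbed objects. The vectors $\xi_1,\xi_2,\xi_3$ span a Lorentzian hyperplane at $q$. Take its unit normal as the $x^3$ direction, and apply Section 4 with $(\zeta_1,\zeta_2,\zeta_3)=(\xi_1,-\xi_2,\xi_3)$.

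Finally, by Lemmas 5 and 6 and density, choose the $b_a$ so that the leading polarizations $h_a$ arriving at $q$ satisfy
$$\mathcal A(h_1,h_2,h_3)_{33}\ne0. \tag{10}$$

These choices refer to the limit $u$, and do not depend on $j$. From now on $j\to\infty$ through the indices at which this triple occurs. We build the beams on the backgrounds $u_j$, with the initial phases just chosen.

**Step 4: expansion of the solution.** Let $v=\tilde u_j-u_j$, and let $\mathsf s$ be the kinetic source $s_j(X_j,e_j^{-1}p)$. Section 3 gives a real solution $v_1$ of $Lv_1=\mathsf s$ supported in the three tubes. In $M$ we use real beams for $0\le r\le R_a$, and remove the endpoint terms in (7) by (W3). These continuations miss $\sigma$. In $M'$ we use (W3) throughout.

By (5) and Taylor's formula, $Lv=\varepsilon\mathsf s+O(\varepsilon^2\lambda^N)$ in $C^{10}$. Hence (E3) gives
$$v=\varepsilon v_1+w,\qquad \|w\|_{C^2}=O(\varepsilon^2\lambda^N). \tag{11}$$
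Away from the emitters, the two controls agree. There,
$$Lv=-Q_2(v,v)-Q_3(v,v,v)+O(\varepsilon^4\lambda^N), \tag{12}$$
where $Q_2$ and $Q_3$ are the symmetric quadratic and cubic Taylor terms of (4) at $u_j$.

**Step 5: the detector.** Let $\tau_0$ be the parallel transport of $\partial_3\otimes\partial_3$ from $q$ to $x_0$. Then $\tau_0^{ab}\kappa_b=0$. With a cutoff $\chi_0$ equal to $1$ near $x_0$, define
$$\tau=\chi_0\,\tau_0\,e^{-i\lambda\kappa\cdot(X-x_0)-\lambda|X-x_0|^2},\qquad I_j=\int(\mathsf R_j)_{ab}\tau^{ab}\,dX .$$
Define $I_j'$ with the same $\tau$. By (6), $I_j-I_j'=O(\lambda^{-\infty})$.

Near $x_0$ we have $v_1=0$, so $v=O(\varepsilon^2\lambda^N)$. Let $h$ and $\delta X$ be the metric and $X$-components of $v$, and put $\Xi=(dX_j)^{-1}\delta X$. Then
$$\mathsf R_j=(X_j)_*\bigl(g_j+h-\mathcal L_\Xi g_j\bigr)+O(\varepsilon^4\lambda^N).$$
The first term is slow. It contributes $O(\lambda^{-\infty})$ to $I_j$, by integration by parts. Therefore
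$$I_j=\langle f,v\rangle+O(\varepsilon^4\lambda^N).$$
After pulling back by $X_j$ and absorbing the volume density into $\tau$, the source $f$ has metric component $\tau$ and $X$-component $2(\operatorname{div}\tau)(dX_j)^{-1}$.

We solve $L^*z=f$. Eliminating the $X$-source produces an $X$-amplitude of order one, whose leading term is linear in $\tau^{ab}\partial_b\Phi_0$. It produces an $e$-amplitude smaller by $\lambda^{-1}$. Since $g$ does not occur in the equation for $X$, only the $e$-amplitude enters the metric equation, through the first-order operator $E^*$. So the leading metric source changes by a term linear in $\tau^{ab}\partial_b\Phi_0$. This term vanishes at the center.

Now use one Gaussian beam in (7), following $\sigma$ into the neighborhood of $\Sigma$ where $v=0$. Its leading amplitude at $q$ tends to a nonzero multiple of $\partial_3\otimes\partial_3$.

The variables $(X,e)$ enter the other equations only through the control. Hence the $(X,e)$-components of $z$ vanish near the lateral boundary of $\mathcal T$, and integration by parts has no boundary terms. In both spacetimes we obtain
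$$I_j=\langle z,Lv\rangle+O(\varepsilon^4\lambda^N). \tag{13}$$
In $M'$, the wave $v_1'$ vanishes near $\operatorname{supp}z'$. So (11)–(13) give
$$I_j'=O(\varepsilon^4\lambda^N). \tag{14}$$

**Step 6: the signal in $M$.** By (11)–(13),
$$I_j=-\varepsilon^2\langle z,Q_2(v_1,v_1)\rangle-2\varepsilon\langle z,Q_2(v_1,w)\rangle-\varepsilon^3\langle z,Q_3(v_1,v_1,v_1)\rangle+O(\varepsilon^4\lambda^N).$$
We remove $w$ by duality. The source $2Q_2(v_1,\cdot)^*z$ is supported near $q$. It is a sum of integrals with phases $\Phi_0\pm\Phi_c$, whose $x$-differentials are non-null and transversal by Step 1. By (W1), it equals $L^*z_2$ for some $z_2$ supported near $q$. There,
$$Lw=-\varepsilon^2Q_2(v_1,v_1)+O(|\varepsilon|^3\lambda^N).$$
Consequently
$$I_j=-\varepsilon^2\langle z,Q_2(v_1,v_1)\rangle+\varepsilon^3\bigl[\langle z_2,Q_2(v_1,v_1)\rangle-\langle z,Q_3(v_1,v_1,v_1)\rangle\bigr]+O(\varepsilon^4\lambda^N). \tag{15}$$

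Each term is an oscillatory integral near $q$. The $x$-differential of its phase is close to $-\xi_0+\sum n_a\xi_a$, with integers $n_a$ satisfying $\sum|n_a|\le3$. This covector vanishes only for $(n_1,n_2,n_3)=(1,-1,1)$. If the supports in Step 3 are small enough, all other terms are $O(\lambda^{-\infty})$. These include the whole $\varepsilon^2$ term.

We count the powers of $\lambda$ in what remains. Each emitted wave carries $\lambda^{-2}$: one factor from the kinetic source and one from (7). The detector wave carries $\lambda^{-1}$, and the interaction contributes $\lambda^2$. Thus
$$I_j=\varepsilon^3\lambda^{-5}\int e^{i\lambda\Theta_j}\bigl(c_0+\lambda^{-1}c_1+\cdots\bigr)\,dx\,dr_0\cdots dr_3+O(\varepsilon^4\lambda^N), \tag{16}$$
where $\Theta_j$ is the phase $\Theta$ computed on $u_j$, and the $c_i$ are slow.

Only terms of the metric equation with two derivatives on metric perturbations contribute to $c_0$. Indeed, the matter equations have order one, and are paired with the matter components of $z$ and $z_2$, which are smaller by $\lambda^{-1}$. With coefficients frozen at $q$, the contributing terms are those of $\mathcal E_0$.

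At the critical point, the divisor used to construct $z_2$ is $-|\zeta_c-\xi_0|^2=-|\zeta_a+\zeta_b|^2$. This is the divisor that determines $h_{ab}$ in Section 4. The bracket in (15) therefore reproduces $-\mathcal A$, paired with the detector's polarization. So the value of $c_0$ at the critical point tends to a nonzero multiple of (10).

It remains to apply stationary phase uniformly in $j$. Discard the Taylor terms of degree greater than $12$ in the Gaussian phase. This changes the integral in (16) by $O(\lambda^{-5})$, because
$$\lambda^{1+o(1)}d^{13}e^{-c\lambda d^2}=O(\lambda^{-5}).$$
We may then replace the shrinking Gaussian cutoff by a fixed one. Next replace the phases by their limits. By (5), the error is $O(|\varepsilon|\lambda^N)=O(\lambda^{-5})$ for large $K$.

We now use the following case of [16, Theorem 7.7.5]. Suppose $\Theta\in C^{16}$ has $\operatorname{Im}\Theta\ge0$ near the support of $c\in C_c^{10}(\mathbb R^8)$. Suppose it has just one critical point $p$ there, which is nondegenerate and has real critical value. Then
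$$\int e^{i\lambda\Theta}c=C_\Theta\,e^{i\lambda\Theta(p)}\lambda^{-4}c(p)+O(\lambda^{-5}\|c\|_{C^{10}}),\qquad C_\Theta\neq0 .$$
It follows that, for some $c_*>0$ and all large $j$ in our subsequence,
$$|I_j|\ge c_*|\varepsilon|^3\lambda^{-9}-O(\varepsilon^4\lambda^N).$$
For $K>N+9$ this contradicts (6) and (14). ∎

## 6. Reconstruction of the diamond

We use standard causality theory [17]. In particular, suppose $x\le q$, $x\ne q$, and $x\not\ll q$. Then every causal curve from $x$ to $q$ is an unbroken null geodesic, which we call an *achronal segment*. It has no pair of conjugate points, except possibly its two endpoints.

### 6.1. Emission times

Fix $0<t_-<t_+<1$. Let $D_0=I^+(\mu(t_-))\cap I^-(\mu(t_+))$, and let $J_0$ be the corresponding compact causal diamond. Choose a ball $B_1$ about $0$ so small that the cylinder $[t_-/2,(1+t_+)/2]\times B_1$ lies in $V$. We also require its bottom to precede $\mu(t_-)$, and its top to follow $\mu(t_+)$, by timelike curves in $U$.

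For $q\in J_0$ and $y\in B_1$, put
$$f_q(y)=\max\{t:(t,y)\le q\}.$$
This is continuous in $(q,y)$, because $\le$ is closed, $\ll$ is open, and the lines $y=\text{const}$ are timelike. Its graph $\mathcal C_q$ consists of the points $x$ of the cylinder with $x\le q$ and $x\not\ll q$.

An achronal segment from $x\in\mathcal C_q$ to $q$ begins inside $\mathcal C_q$. Conversely, a null segment contained in $\mathcal C_q$ extends to an achronal segment ending at $q$, since a corner would create a timelike curve.

**Lemma 8.** For every such $B_1$, the map $q\mapsto f_q$ is injective on $J_0$.

*Proof.* Suppose $\mathcal C_{q_1}=\mathcal C_{q_2}$ with $q_1\neq q_2$. By the preceding observation, each other point $x$ of this graph is joined to both points by one achronal segment. Say $q_1<q_2$. The null geodesic from $q_1$ to $q_2$ is unique, since otherwise $x\ll q_2$. So the three-dimensional graph lies on one geodesic, which is impossible. ∎

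### 6.2. Matching the points

**Proposition 9.** For each $q\in D_0$ there is $q'\in D_0'$ with $f'_{q'}=f_q$.

*Proof.* There is a future null segment without conjugate points from $q$ to a point of $V$ that precedes $\mu(t_+)$ by a timelike curve in $U$. If $q\in\mu$, take a short segment. Otherwise, follow an achronal segment to the first point of $\mu$ in $J^+(q)$, and stop just before it.

Vary the direction at $q$ over a small disc $\Delta$. This gives received rays $\sigma_\vartheta$, $\vartheta\in\Delta$, which pass through $q$ and are pairwise disjoint to the future of $q$. If $\Delta$ is small, strong causality shows that their counterparts $\sigma'_\vartheta$ are also distinct geodesics.

The Gauss lemma gives
$$g(\dot\sigma_\vartheta,\partial_\vartheta\sigma_\vartheta)=0. \tag{17}$$
This expression is constant along each geodesic of any family of null geodesics. At the initial points it depends only on the record. So (17) also holds in $M'$.

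In either spacetime, call a point a *focus* if it lies on the rays for a nonempty open set of $\vartheta$. In $M$, every focus lies in $J^-(q)$.

*Claim 1. If the rays meet an interval of a null geodesic $\gamma$ for a nonmeagre set of $\vartheta$, then that interval contains a focus.*

Discard the at most one ray that lies along $\gamma$. Near any intersection, two of the equations $\sigma_\vartheta(r)=\gamma(l)$ determine $r$ and $l$ as $C^1$ functions of $\vartheta$. Countably many such patches cover all intersections. By Baire's theorem, all four equations hold on an open set of $\vartheta$ in one patch, with $l(\vartheta)$ in the given interval. Differentiate and pair with $\dot\sigma_\vartheta$. By (17),
$$g(\dot\sigma_\vartheta,\dot\gamma)\,dl=0.$$
Non-parallel null vectors are not orthogonal, so $l$ is locally constant. This proves Claim 1.

*Claim 2. Suppose that, in one of the spacetimes, $p$ lies on all the rays and no focus is strictly later than $p$. If $x\in V$ is joined to $p$ by an achronal segment, then in the other spacetime $J^+(x)$ contains a focus.*

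Let $\gamma$ be the emitted ray along this segment, starting slightly after $x$. It satisfies the conjugate point hypothesis of Proposition 7. No ray of the family, except possibly one lying along $\gamma$, meets $\gamma$ before $p$: otherwise there would be a broken causal curve from $x$ to $p$. By Claim 1, only a meagre set of the rays meet $\gamma$ after $p$.

Proposition 7 therefore applies for a residual set of $\vartheta$. Their counterparts meet the counterpart of $\gamma$. By Claim 1, that counterpart contains a focus. This proves Claim 2.

Let $J'=J^+(\mu(0))\cap J^-(\mu(1))$ in $M'$. Cover it by finitely many causally convex sets, each contained in a convex normal neighborhood. Two distinct null geodesics meet at most once in each set. So the number of points of $J'$ common to an open subfamily of the rays is bounded. Shrink $\Delta$ so that this number is maximal. Then every focus in $J'$ lies on all the rays.

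Apply Claim 2 with $p=q$. Every $x\in\mathcal C_q\setminus\{q\}$ precedes a focus in $M'$, and this focus lies in $J'$. Let $q'$ be the latest focus in $J'$. No focus is later than $q'$, since such a focus would also lie in $J'$. By closedness of the causal relation, $\mathcal C_q\subset J^-(q')$. In particular,
$$\mu(t_-)\ll\mu(f_q(0))\le q'\ll\mu(t_+).$$
Thus $q'\in D_0'$ and $f_q\le f'_{q'}$.

Now apply Claim 2 with $p=q'$. Every $x\in\mathcal C'_{q'}\setminus\{q'\}$ precedes a focus in $M$, and hence precedes $q$. So $f'_{q'}\le f_q$. ∎

### 6.3. The conformal diffeomorphism

By Lemma 8 and compactness, $q\mapsto f_q$ is a homeomorphism of $J_0$ onto its image in $C(B_1)$. Proposition 9 and its symmetric version therefore give a homeomorphism $\Psi:D_0\to D_0'$ with $f'_{\Psi(q)}=f_q$. By Lemma 8, these maps are compatible as $t_-\to0$ and $t_+\to1$. They define a homeomorphism $\Psi:D\to D'$.

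Near a point of $\mu$, strong causality shows that both causal relations are determined inside $U$. Hence $f_q=f'_q$ near $y=0$ when $q$ is close to $\mu$. By Lemma 8, $\Psi$ is the identity near $\mu((0,1))$.

To prove that $\Psi$ is conformal, we use emission times as coordinates, following [5]. Fix $q$. Take an achronal segment from a point of $\mathcal C_q\setminus\{q\}$ to $q$, and an interior point $x^+\in\mathcal C_q$ close to its start. By Section 6.1, its initial piece also extends in $M'$ to an achronal segment ending at $\Psi(q)$. In both spacetimes, the remaining segment from $x^+$ is the unique causal curve between its endpoints and has no conjugate points.

For $\tilde q$ near $q$ and $y$ near $y(x^+)$, the achronal segments defining $f_{\tilde q}(y)$ are therefore close to this one. The implicit function theorem, applied to the exponential map, shows that $f_{\tilde q}(y)$ is $C^{k-2}$ in $(\tilde q,y)$. Its differential in $\tilde q$ is a nonzero null covector tangent to the segment. The direction of this covector depends submersively on $y$, since $\mathcal C_q$ is here a regular piece of the light cone of $q$. The same holds in $M'$.

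Thus, for four generic values $y_i$, the functions $f_{\,\cdot}(y_i)$ and $f'_{\,\cdot}(y_i)$ are coordinates near $q$ and $\Psi(q)$ respectively. In these coordinates $\Psi$ is the identity, so it is a $C^{k-2}$ diffeomorphism. It maps an open piece of each null cone into a null cone. Two Lorentzian quadratic forms with this property are proportional. Hence
$$\Psi^*g'=\beta^{-2}g,\qquad \beta>0 .$$

### 6.4. The conformal factor

By (a) and causal convexity, each line $y=\text{const}$ meets $D$ in an interval containing $t=\frac12$. So $U\cap D$ is connected. In dimension at least three, a conformal map on a connected domain is determined by its restriction to an open set. Thus $\Psi$ is the identity on $U\cap D$. Likewise, $\Psi^{-1}$ is the identity on $U\cap D'$.

It follows that $g$ and $\Psi^*g'$ have the same trace-free Ricci tensor. On $U\cap D$ the metrics coincide, and on $D\setminus U$ both are Einstein. The conformal transformation law is
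$$\operatorname{Ric}(\beta^{-2}g)=\operatorname{Ric}(g)+2\beta^{-1}\nabla^2\beta+(\text{a function})\,g .$$
Hence $\beta$ is affine along every null geodesic.

Every point of $D\setminus\mu$ is joined to $\mu((0,1))$ by a null geodesic in $D$, and $\beta=1$ near $\mu$. So $\beta\equiv1$. This proves Theorems A and B. ∎

## 7. Scalar fields

Let $\phi=(\phi_1,\dots,\phi_n)$ be scalar fields with a given smooth potential $\mathcal V$. Replace the vacuum equations by
$$\operatorname{Ric}(g)=\sum_\ell d\phi_\ell\otimes d\phi_\ell+\mathcal V(\phi)g,\qquad \Box_g\phi_\ell=\partial_\ell\mathcal V(\phi).$$
Add the gas in the laboratory as before. Assume $\phi$ is $C^k$ and smooth near $\Sigma$, and include $\phi|_U$ in the record. There is no source in the scalar equations.

**Theorem C.** For this system Proposition 3 holds, and Theorems A and B hold with a conformal diffeomorphism in place of an isometry. No non-degeneracy condition on $\phi$ is needed.

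*Proof.* Adjoin the reduced equation $g^{ab}\bar\nabla_a\bar\nabla_b\phi=\mathcal V'(\phi)$ to (4), and group $\phi$ with the metric. The scalar stress-energy tensor is conserved, so Section 2 is unchanged. The wave part still has scalar principal symbol, so (W1)–(W3) are unchanged.

The scalar equation contains no derivative of $g$. An emitted beam therefore has zero leading scalar amplitude, and its leading metric amplitude is transported as before. By transposition, the leading metric amplitude of the detector beam is also transported as before.

The new nonlinear terms with two derivatives each contain a scalar perturbation. So they do not contribute to $c_0$ in (16), and Proposition 7 holds. Sections 6.1–6.3, and the first paragraph of Section 6.4, do not use the field equations. They give the conclusion. ∎
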